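\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,eucal}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{conj}[subsubsection]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\thmref}[1]{Theorem~\ref{#1}}
\nc{\propref}[1]{Proposition~\ref{#1}}
\nc{\lemref}[1]{Lemma~\ref{#1}}
\nc{\corref}[1]{Corollary~\ref{#1}}
\nc{\conjref}[1]{Conjecture~\ref{#1}}
\nc{\secref}[1]{Sect.~\ref{#1}}
\nc{\bC}{{\mathbf C}}
\nc{\bD}{{\mathbf D}}
\nc{\bE}{{\mathbf E}}
\nc{\bW}{{\mathbf W}}
\nc{\BA}{{\mathbb A}}
\nc{\BG}{{\mathbb G}}
\nc{\BR}{{\mathbb R}}
\nc{\BZ}{{\mathbb Z}}
\nc{\CF}{{\mathcal F}}
\nc{\CH}{{\mathcal H}}
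\nc{\fb}{{\mathfrak b}}
\nc{\fg}{{\mathfrak g}}
\nc{\fh}{{\mathfrak h}}
\nc{\fk}{{\mathfrak k}}
\nc{\fm}{{\mathfrak m}}
\nc{\fn}{{\mathfrak n}}
\nc{\fq}{{\mathfrak q}}
\nc{\fs}{{\mathfrak s}}
\nc{\ft}{{\mathfrak t}}
\nc{\fv}{{\mathfrak v}}
\nc{\Dmod}{\on{D-mod}}
\nc{\QCoh}{\on{QCoh}}
\nc{\Vect}{\on{Vect}}
\nc{\Funct}{\on{Funct}}
\nc{\CHom}{{\mathcal Hom}}
\nc{\Av}{\on{Av}}
\nc{\Ad}{\on{Ad}}
\nc{\Ind}{\on{Ind}}
\nc{\Heis}{\on{Heis}}
\nc{\colim}{\operatorname*{colim}}
\nc{\fin}{{\on{fin}}}
\nc{\eps}{\varepsilon}

\title[Second adjointness for loop groups]{Second adjointness for categorical representations of loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{Long intertwining functors and second adjointness}

\sssec{}

Let $G$ be a connected reductive group, and let $P=MU$ and $P^-=MU^-$ be opposite parabolic subgroups. Over a $p$-adic field, Bernstein's second adjointness theorem \cite{Ber} says that induction from $P$ is left adjoint to the Jacquet functor for $P^-$. One can state it as follows: the $U$-invariant $M$-smooth vectors in the completion of a smooth representation map isomorphically onto its $U^-$-coinvariants.

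\sssec{}

When representations are replaced by categories, this map becomes the \emph{long intertwining functor} $\Upsilon$. For finite-dimensional groups it is the basic tool of Chen, Gaitsgory and Yom Din \cite{CGY} and of Gaitsgory and Yom Din \cite{GY}. It is an equivalence on $\fg$-modules with a fixed central character. Those papers use it to describe the Casselman-Jacquet functor and the Serre functor, and to conjecture a second adjointness for $(\fg,K)$-modules, in analogy with $p$-adic groups and with the geometric Langlands theory.

\sssec{}

The geometric counterpart of the $p$-adic group itself is the loop group $LG=G(k((t)))$. Its smooth representations are replaced by DG categories with an action of $\Dmod(LG)$, and these form the automorphic side of the local geometric Langlands program. Such a category $\bC$ has two Jacquet modules, the invariants and the coinvariants, and they are compared by the $LM$-equivariant functor
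\begin{equation}\label{e:Ups}
\Upsilon:\bC^{LU}\hookrightarrow \bC\to \bC_{LU^-}.
\end{equation}
The following categorical form of Bernstein's theorem was proposed by S.~Raskin; we know it from \cite{Ch}.

\begin{conj}\label{c:Raskin}
The functor $\Upsilon$ is an equivalence for every $LG$-category $\bC$.
\end{conj}

The earlier results that we know of concern unramified or Iwahori level. For a Borel subgroup, Raskin \cite{Ra1} identified the $T[[t]]$-equivariant part of the Jacquet module with the Iwahori invariants. L.~Chen \cite{Ch} proved the conjecture for D-modules on the affine Grassmannian and on the affine flag variety.

\ssec{The results}

\sssec{}

We show that \conjref{c:Raskin} holds for every parabolic and at arbitrary depth, once the spectral parameters of $\bC$ are not allowed to vary in continuous families. We also show that it fails without such a condition.

The condition is expressed through \emph{types}, defined in \secref{ss:types}. A type is a triple $\tau=(x,X,\chi)$. Here $x$ is a point of the standard apartment, $X\in\fg((t))$ is a semisimple ``irregular part'', and $\chi$ is a character sheaf on a torus $S$ that centralizes $X$. It defines a full subcategory $\bC^\tau\subset\bC$, and we say that $\tau$ \emph{occurs} in $\bC$ if $\bC^\tau\neq 0$. For $X=0$ this is the category of $\chi$-monodromic objects for an Iwahori subgroup. The element $X$ may have any depth, and its centralizer need not be split.

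Let $\bC^\fin\subset \bC$ be the full subcategory generated by all the $\bC^\tau$ under colimits and the action of $\Dmod(LG)$. We call $\bC$ \emph{spectrally finite} if $\bC^\fin=\bC$. The same definitions apply to $LM$. Here is the main result.

\begin{thm}\label{t:main}
Let $\bC$ be an $LG$-category.

\smallskip\noindent{\em(a)} The functor $\Upsilon$ induces an equivalence $(\bC^{LU})^\fin\to(\bC_{LU^-})^\fin$.

\smallskip\noindent{\em(b)} If $\bC$ is spectrally finite, then so are $\bC^{LU}$ and $\bC_{LU^-}$, and $\Upsilon$ is an equivalence.

\smallskip\noindent{\em(c)} For any $\bC$, the functor $\Upsilon$ is conservative, and its image generates $\bC_{LU^-}$ under colimits.
\end{thm}

For an $LM$-category $\bD$ put $\Ind_P^G(\bD)=\Dmod(LG)\otimes_{\Dmod(LP)}\bD$.

\begin{cor}\label{c:adj}
{\em(a)} If $\bD$ is a spectrally finite $LM$-category and $\bC$ is any $LG$-category, then
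$$\Funct_{LG}(\Ind_P^G(\bD),\bC)\simeq\Funct_{LM}(\bD,\bC_{LU^-}).$$

\noindent{\em(b)} If $\bC$ is spectrally finite and dualizable, then $\bC_{LU^-}$ is dualizable, and $(\bC_{LU^-})^\vee\simeq(\bC^\vee)_{LU}$.
\end{cor}

Point (a) is second adjointness in its usual form. Point (b) is the loop group version of the compatibility of Jacquet functors with contragredient duality, which \cite{GY} discusses for $(\fg,K)$-modules.

\sssec{}

The next theorem shows that types see all $LG$-categories, and that spectral finiteness means exactly the absence of continuous parameters. It is needed for points (b) and (c) of \thmref{t:main}. Rational and associate types are defined in \secref{sss:rational}.

\begin{thm}\label{t:structure}
Let $\bC$ be an $LG$-category.

\smallskip\noindent{\em(a)} If $\bC\neq0$, then some type occurs in $\bC$ after an extension of the ground field.

\smallskip\noindent{\em(b)} $\bC$ is spectrally finite if and only if every type that occurs in it, over any extension of $k$, is $k$-rational.

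\smallskip\noindent{\em(c)} We have $\bC^\fin=\bigoplus_\fb\bC_\fb$, where $\fb$ runs over the classes of associate types, and $\bC_\fb$ is generated by the $\bC^\tau$ with $\tau\in\fb$.
\end{thm}

For example, $\Dmod(LG)^\tau$ is spectrally finite for the remaining action of $LG$. So are the categories of D-modules on the affine Grassmannian and on the affine flag variety. By (b), the class is closed under limits, colimits and passage to $LG$-stable subcategories.

\begin{thm}\label{t:false}
Let $P\neq G$ and $\bC=\Dmod(LG)$. Then $\Upsilon$ is not an equivalence. Thus \conjref{c:Raskin} is false as stated.
\end{thm}

The obstruction is that the Gamma function has infinitely many poles. We have an imprecise recollection that the failure of the unrestricted conjecture has been mentioned by experts. We know of no written proof, so we give one, but we claim no priority for the fact itself.

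\sssec{}

Two questions are left open. We work at a single point of a curve, and do not treat the factorizable version, which \cite{Ch} establishes for the affine Grassmannian. Also, in \thmref{t:false} it is the parameter $\chi$ that varies. We do not know whether $\Upsilon$ can fail to be an equivalence when only $X$ varies.

\ssec{The method and its sources}

\sssec{}

Let $\tau=(x,X,\chi)$ be a type for $M$. Moving $x$ along a line in the direction determined by $P$ gives a sequence of types for $G$, with averaging functors between the corresponding subcategories of $\bC$. The limit of this sequence is $(\bC^{LU})^\tau$, and its colimit is $(\bC_{LU^-})^\tau$. Each functor in it is the tensor product of a Fourier transform and a finite-dimensional long intertwining functor, and hence is an equivalence.

This does not yet prove the theorem, since a functor that is an equivalence on types can fail to respect the way they are glued. That is what happens in \thmref{t:false}. The second ingredient is a properness statement, \propref{p:proper}, which rules this out within $\bC^\fin$. The third is \thmref{t:structure}(a).

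\sssec{}

The plan comes from the theory of $p$-adic groups. Computing Jacquet modules on a type by means of an invertible Hecke operator is the method of covers of Bushnell and Kutzko \cite{BK}. Our subgroups are analogs of those of Roche \cite{Ro}, Yu \cite{Yu} and Kim--Yu \cite{KY}. Those of Roche were geometrized by Kamgarpour and Schedler \cite{KS}.

\thmref{t:structure}(a) is a categorical version of the exhaustion theorems of Kim \cite{Ki} and Fintzen \cite{Fi}. Its proof iterates the argument of Moy and Prasad \cite{MP}, and resembles the reduction theory of formal connections \cite{BV}. The first step of the iteration, for categories, is due to D.~Yang \cite{Ya}.

We borrow the term ``spectrally finite'' from Gaitsgory, Rozenblyum and Varshavsky \cite{GRV}, who obtain a second adjunction for finite-dimensional groups under a condition of this name. We also recall that Dhillon, Varshavsky and Yang have announced work on local geometric Langlands with restricted variation. We have not seen it, and \thmref{t:structure} may overlap with it.

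\ssec{Organization of the paper}

\secref{s:recall} collects the known facts that we use, and \secref{s:types} introduces types. In \secref{s:Jacquet} we compute both Jacquet modules on a type. In \secref{s:exist} we prove that types exist. The main theorem is proved in \secref{s:fin}, and the counterexample is given in \secref{s:false}.

\ssec{Notation and conventions}

\sssec{}

The field $k$ is algebraically closed of characteristic $0$. DG categories are cocomplete and functors are continuous. An \emph{extension} of $k$ means an algebraically closed field $k'\supset k$. We write $\bC_{k'}=\bC\otimes\Vect_{k'}$; this operation commutes with limits and colimits of categories.

\sssec{}

We fix a maximal torus $T\subset M$, and a cocharacter $\lambda$ of the center of $M$ whose positive, zero and negative weight spaces in $\fg$ are the Lie algebras of $U$, $M$ and $U^-$. We also fix a faithful representation of $G$, in which all eigenvalues are taken, and a non-degenerate invariant form on $\fg$. For $Y,Z\in\fg((t))$, let $\langle Y,Z\rangle\in k$ be the coefficient of $t^0$ in the value of this form on $Y$ and $Z$.

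\section{Recollections on groups acting on categories}\label{s:recall}

\ssec{Invariants and coinvariants}

\sssec{}\label{sss:inv}

We refer to \cite{Be,Ra2} for actions of loop groups. Let $\bC$ be an $LG$-category, $K\subset LG$ a pro-unipotent subgroup (not necessarily open), and $\psi:K\to\BG_a$ a character. The category $\bC^{K,\psi}$ is a full subcategory of $\bC$. The right adjoint $\Av_*^{K,\psi}$ of the inclusion is convolution with an idempotent $e_{K,\psi}$. We use the following properties.

\smallskip\noindent(i) If multiplication $K_1\times\dots\times K_n\to K$ is an isomorphism of schemes, then $e_{K,\psi}$ is the convolution of the $e_{K_i,\psi}$.

\smallskip\noindent(ii) If $K_1\supset K_2\supset\dots$ have trivial intersection, then $\colim_n e_{K_n}\star c\simeq c$ for all $c\in\bC$.

\smallskip\noindent(iii) The assignment $\bC\mapsto\bC^{K,\psi}$ commutes with limits, colimits and extension of scalars.

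\sssec{}

Write $LU$ as an increasing union of pro-unipotent subgroups $U_n$. Then
$$\bC^{LU}=\bigcap_n\bC^{U_n},\qquad \bC_{LU}=\colim_n\bC^{U_n},$$
where the colimit is taken along the averaging functors. Both are $LM$-categories.

\ssec{Fourier and Mellin transforms}

\sssec{}

Let a vector group $A$ act on $\bE$. By Fourier transform, $\bE$ is a module over $\Dmod(A^*)$ with its tensor product. For $Z\to A^*$ put
$$\bE|_Z=\bE\underset{\Dmod(A^*)}\otimes\Dmod(Z).$$
If $Z$ is the affine subspace of characters that restrict to $\psi$ on a subspace $A_1\subset A$, then $\bE|_Z=\bE^{A_1,\psi}$.

\sssec{}\label{sss:Mellin}

Let a torus $S$ act on $\bE$. The Mellin transform identifies the convolution category $\Dmod(S)$ with $\QCoh(\fs^*/X^*(S))$. For $\chi\in\fs^*/X^*(S)$, let $\bE_\chi\subset\bE$ be the \emph{$\chi$-monodromic} subcategory, generated by the $(S,\chi)$-equivariant objects. The right adjoint of the inclusion is convolution with an idempotent $\pi_\chi$, whose Mellin transform is the local cohomology of the structure sheaf at $\chi$. Hence $\bE\mapsto\bE_\chi$ commutes with limits and colimits.

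By the Barr-Beck theorem, an $S$-functor that is an equivalence on $(S,\chi)$-equivariant categories is an equivalence on $\chi$-monodromic ones.

\sssec{}\label{sss:detect}

For a scheme $Y$ of finite type, $\QCoh(Y)$ is generated by the residue fields of the points of $Y$. Hence $\Dmod(Y)$ is generated by $\delta$-modules at field-valued points, and $\Dmod(S)$ is generated by character sheaves defined over extensions of $k$. This has three consequences.

\smallskip\noindent(i) A non-zero D-module has a non-zero $!$-fiber at some field-valued point.

\smallskip\noindent(ii) If a vector group $A$ acts on $\bE\neq0$, then $\bE_{k'}^{A,\xi}\neq0$ for some $k'$ and $\xi\in A^*(k')$.

\smallskip\noindent(iii) If a torus $S$ acts on $\bE$ and $c\neq0$ is an object of $\bE$, then $\pi_\chi\star c\neq0$ in $\bE_{k'}$ for some $k'$ and some $\chi$ over $k'$.

\ssec{Induction}

\sssec{}

For $Q'\subset Q$ we write $\Ind_{Q'}^Q=\Dmod(Q)\otimes_{\Dmod(Q')}-$.

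We will meet functors between categories built functorially from an $LG$-category $\bC$. We call such a functor \emph{adjointable} if its right adjoint is continuous, is equivariant for the group that acts, and commutes with all $LG$-functors $\bC\to\bC'$. Adjointable functors are closed under composition and induction.

\sssec{}\label{sss:Mackey}

Let $Q$ act on $\bE$ and linearly on $A^*$, compatibly with a $\Dmod(A^*)$-module structure on $\bE$. Let $Z\subset A^*$ be a closed subvariety stable under $Q'$, and let $p:Q\times^{Q'}Z\to A^*$ be the action map. A $Q$-category over $Q/Q'$ is induced from its fiber, so
$$\Ind_{Q'}^Q(\bE|_Z)\simeq\bE|_{Q\times^{Q'}Z}.$$
The action functor from this category to $\bE$ is $p_*$. If $p$ is proper, it is adjointable, with right adjoint $p^!$.

\sssec{}\label{sss:parahoric}

Let $Q\subset LG$ be a parahoric subgroup. Then $\Ind_Q^{LG}(\bC)\simeq\Dmod(LG/Q)\otimes\bC$, and the action functor to $\bC$ is direct image along the ind-proper ind-scheme $LG/Q$. So it is adjointable.

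\ssec{Reductive groups}

Let $L$ be a connected reductive group, $S$ a maximal torus, and $N_\pm$ the unipotent radicals of two opposite Borel subgroups containing $S$.

\begin{thm}\label{t:known}
Let $\bE$ be an $L$-category.

\smallskip\noindent{\em(a)} If $\bE\neq0$, then $\bE^{N_+}\neq0$.

\smallskip\noindent{\em(b)} For every $\chi$, the functor $\Av_*^{N_-}:(\bE^{N_+})_\chi\to(\bE^{N_-})_\chi$ is an equivalence.
\end{thm}

Point (a) is the theorem of Ben-Zvi, Gunningham and Orem \cite{BGO}. For (b) it is enough to treat $\bE=\Dmod(L)$, and by \secref{sss:Mellin} we may pass to $(S,\chi)$-equivariant objects. The assertion is then the invertibility of the intertwining functor of Beilinson and Bernstein between twisted D-modules on the flag variety; see \cite{BB} and \cite[Ch.~3]{Mi}.

\ssec{Heisenberg groups}

\sssec{}

Let $V$ be a symplectic representation of $L$. Let $\bE$ be a category with an action of $L\ltimes\Heis(V)$, on which the central $\BG_a$ acts by the exponential character. The basic example is the category $\bW$ of modules over the Weyl algebra of $V$. The group $L$ acts on it because $\mathfrak{sp}(V)$ embeds in the Weyl algebra.

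Fourier transform identifies the convolution category of D-modules on $\Heis(V)$ with this central character with the category of endofunctors of $\bW$. This gives the Stone--von Neumann decomposition
$$\bE\simeq\bW\otimes\bE_0,\qquad\bE_0=\Funct_{\Heis(V)}(\bW,\bE).$$
Here $\Heis(V)$ acts on the first factor and $L$ acts diagonally.

\sssec{}

For $\mu\in X_*(S)_\BR$, decompose $V=V_-\oplus V_0\oplus V_+$ by the sign of the weights of $\mu$. Let $N_\pm\subset L$ be the unipotent radicals of the corresponding opposite parabolics.

\begin{lem}\label{l:Heis}
{\em(a)} If $\bE\neq0$, then $\bE^{V_+N_+}\neq0$. Also $\bE^{V'}\neq0$ for any isotropic subspace $V'\subset V$.

\smallskip\noindent{\em(b)} Suppose that $\mu$ is regular for $L$ and that $S$ acts trivially on $V_0$. Then
$$\Av_*^{V_-N_-}:(\bE^{V_+N_+})_\chi\to(\bE^{V_-N_-})_\chi$$
is an equivalence for every $\chi$.
\end{lem}

\begin{proof}
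For isotropic $V'$, the category $\bW^{V'}$ consists of modules on which $V'$ acts locally nilpotently. It is equivalent to the category of modules over the Weyl algebra of $V'^\perp/V'$. This proves the second assertion of (a).

The Lie algebra of $N_+$ maps to quadratic elements of positive $\mu$-weight, and these lie in the left ideal generated by $V_+$. So it acts locally nilpotently on the objects of $\bW^{V_+}$. That is, $N_+$ acts trivially on this category, and on $\bW^{V_+}\otimes\bE_0$ averaging over $N_+$ affects only the second factor. The same holds with the signs reversed. Therefore
$$\bE^{V_\pm N_\pm}=\bW^{V_\pm}\otimes\bE_0^{N_\pm},\qquad \Av_*^{V_-N_-}=\Av_*^{V_-}\otimes\Av_*^{N_-}.$$
Now (a) follows from \thmref{t:known}(a).

For (b), write $\bW=\bW(V_0)\otimes\bW(V_+\oplus V_-)$. The torus $S$ acts only on the second factor, which is the category of D-modules on a vector space. Its two subcategories of invariants are generated by the constant D-module and by the $\delta$-module. Both are equivalent to $\Vect$, and averaging is an $S$-equivariant equivalence between them. An action of $S$ on $\Vect$ is given by a character sheaf $\rho$. So our functor is the tensor product of an equivalence with
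$$\Av_*^{N_-}:(\bE_0^{N_+})_{\chi-\rho}\to(\bE_0^{N_-})_{\chi-\rho},$$
and \thmref{t:known}(b) applies.
\end{proof}

\section{Types}\label{s:types}

\ssec{Polar data}

\sssec{}

A point $x\in X_*(T)_\BR$ defines a grading of $\fg((t))$, in which $t^n\fg_\alpha$ has degree $n+\alpha(x)$ and $t^n\ft$ has degree $n$. For a graded subspace $\fv$ we write $\fv_j$ for its component of degree $j$, and $\fv_{\geq j}$, $\fv_{>j}$ for the completed sums. We add $x$ as a subscript when necessary. The form $\langle\,,\rangle$ pairs degree $j$ with degree $-j$.

Let $G_x\subset LG$ be the connected reductive subgroup whose Lie algebra is the component of degree $0$.

\sssec{}

A \emph{polar datum} is a pair $(x,X)$, where $X=\sum_{r>0}X_r$ is a finite sum of commuting semisimple elements, with $X_r$ homogeneous of degree $-r$. The numbers $r$ with $X_r\neq0$ are its \emph{depths}.

For $r\geq0$, let $\fg^{\leq r}\subset\fg((t))$ be the common centralizer of the $X_{r'}$ with $r'>r$. Put
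$$\fh=\fg^0=\fg^{\leq0},\qquad \fg^r=[X_r,\fg^{\leq r}]\quad\text{for } r>0.$$
Then $\fg((t))=\bigoplus_{r\geq0}\fg^r$ is an orthogonal decomposition into graded subspaces, and $\fh$ is the centralizer of $X$. For $r>0$ the operator $\on{ad}X_r$ is bijective on $\fg^r$. We have
\begin{equation}\label{e:brackets}
[\fg^r,\fg^{r'}]\subset\fg^r\ \text{ for } r'<r,\qquad[\fg^r,\fg^r]\subset\fg^{\leq r}.
\end{equation}

Let $L\subset G_x$ be the connected reductive subgroup with Lie algebra $\fh_0$.

\sssec{}\label{sss:Vinberg}

Setting $t=1$ identifies the spaces $\fh_j$ with the components of an $\BR/\BZ$-grading of a Levi subalgebra of $\fg$. The theory of graded Lie algebras \cite{Vi} gives the following facts. Each involves finitely many rational linear conditions on $x$ and $j$, so in proving it one may assume that the grading is periodic.

\smallskip\noindent(i) The Jordan components of an element of $\fh_j$ lie in $\fh_j$. A nilpotent element of $\fh_j$ has weight $2$ for some cocharacter of $L$.

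\smallskip\noindent(ii) The semisimple elements of $\fh_j$ with a given characteristic polynomial form finitely many $L$-orbits, and these are closed.

\smallskip
A coefficient of degree $d$ of the characteristic polynomial of an element of $\fh_j$ is a multiple of $t^{jd}$. Hence the depths of all polar data lie in $\frac1{n!}\BZ$, where $n$ is the dimension of the faithful representation.

\sssec{}

Let $s\geq0$ be smaller than all the depths. Put
$$\fk(s)=\fh_{>s}\oplus\bigoplus_{r>0}\fg^r_{>r/2},\qquad
\fq=\fh_{\geq0}\oplus\bigoplus_{r>0}\fg^r_{\geq r/2},\qquad
V=\bigoplus_{r>0}\fg^r_{r/2},$$
and let $\psi_X=\langle X,-\rangle$. For $s>0$ we write $s-$ for a number slightly smaller than $s$, so that $\fk(s-)=\fk(s)\oplus\fh_s$. The space $\fk(s-)$ is also defined when $s$ is the smallest depth.

\begin{lem}\label{l:groups}
The space $\fq$ is a Lie algebra, $\fk(s)$ is an ideal in it, and $\psi_X$ vanishes on $[\fq,\fk(s)]$. The form $\psi_X([-,-])$ on $V$ is non-degenerate.
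\end{lem}

\begin{proof}
The first two assertions follow from \eqref{e:brackets}, since $\fg^{\leq r}_{\geq r}\subset\fk(s)$ for each depth $r$. Next, $\psi_X([Y,Z])=\langle[X,Y],Z\rangle$. The space $[X,\fq]$ lies in $\bigoplus_{r>0}\fg^r_{\geq-r/2}$, which is orthogonal to $\fk(0)$. Finally, the summands of $V$ are orthogonal for our form. On $\fg^r_{r/2}$ it equals $\langle[X_r,-],-\rangle$, which is non-degenerate.
\end{proof}

\sssec{}

Let $K(s)=K(x,X,s)$ be the pro-unipotent group with Lie algebra $\fk(s)$. Let $Q=L\ltimes Q^+$ be the connected group with Lie algebra $\fq$, where $Q^+$ has Lie algebra $\fk(0)\oplus V$. By the lemma, $\psi_X$ is a $Q$-invariant character of $K(s)$. So $Q$ acts on
$$\bC(x,X,s):=\bC^{K(s),\psi_X}.$$
We abbreviate $\bC(x,X)=\bC(x,X,0)$. On this category the action of $Q$ amounts to an action of $L\ltimes\Heis(V)$ with the exponential central character.

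\ssec{The definition of types}\label{ss:types}

\sssec{}\label{sss:apartment}

Let $S$ be the neutral component of the centralizer of $X$ in $T$. We say that $(x,X)$ is \emph{in normal form} if $S$ is a maximal torus of $L$. This can always be achieved by conjugating by $G_x$.

Assume it, and put $\BA_X=x+X_*(S)_\BR$. For $y\in\BA_X$ the pair $(y,X)$ is again a polar datum, with the same spaces $\fg^r$. It is in normal form, because the zero weight space of $S$ in $\fh_{y,0}$ does not depend on $y$. Translation of $y$ by $\mu\in X_*(S)$ is effected by conjugation by $\mu(t)^{\pm1}$, which fixes $X$.

The torus $S$ has finitely many weights on $\fg((t))$, and the set of degrees is discrete. So for any $\mu\in X_*(S)_\BR$ and small $\eps>0$ we have $K(x+\eps\mu,X,0)=K(x,X,0)\,V_+N_+$, in the notation of \lemref{l:Heis}. Thus
\begin{equation}\label{e:nearby}
\bC(x\pm\eps\mu,X)=\bC(x,X)^{V_\pm N_\pm}.
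\end{equation}

\sssec{}

We call a polar datum in normal form \emph{generic} if $S$ acts trivially on $\fh_0$ and on $V$; in this case $L=S$. The generic points form the complement of a locally finite arrangement of hyperplanes in $\BA_X$.

A \emph{type} is a triple $\tau=(x,X,\chi)$, where $(x,X)$ is generic and $\chi\in\fs^*/X^*(S)$. We set
$$\bC^\tau=\bC(x,X)_\chi.$$
This is the image of convolution with the idempotent $e_\tau=\pi_\chi\star e_{K(0),\psi_X}$. So $\bC\mapsto\bC^\tau$ commutes with limits, colimits and extension of scalars.

Since $S$ acts trivially on $Q^+/K(0)$, the group $Q$ normalizes $S\cdot K(0)$ together with its character sheaf $(\chi,\psi_X)$. In particular, $Q$ acts on $\bC^\tau$.

\sssec{}\label{sss:rational}

A type over an extension $k'$ is \emph{rational} if the eigenvalues of $X$ have coefficients in $k$, and $\chi$ comes from $X^*(S)\otimes k$. The eigenvalues in question are of the form $\sum c_rt^{-r}$.

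Two types $\tau$ and $\tau'$ are \emph{associate} if some element of $LG$, defined over an extension of their field of definition, conjugates $(X,S,\chi)$ to $(X',S',\chi')$. A type associate to a rational one is rational.

\begin{lem}\label{l:descend}
A rational type over $k'$ is conjugate under $G_x(k')$ to a type defined over $k$.
\end{lem}

\begin{proof}
Treat the $X_r$ in order of decreasing depth. Suppose that those of depth greater than $r$ are defined over $k$, and apply \secref{sss:Vinberg}(ii) to their centralizer. The element $X_r$ is a $k'$-point of a $k$-variety with finitely many orbits, so it is conjugate to a $k$-point.

Once $X$ is defined over $k$, so is the torus $L$, and we conjugate it into $T$ by an element of $G_x(k)$. An isomorphism of tori preserves the rationality of $\chi$.
\end{proof}

\ssec{Refining a polar datum}

Let $(x,X)$ be a polar datum, and let $s>0$ be smaller than its depths. Let $Y\in\fh_{-s}$ be semisimple. Then $(x,X+Y)$ is a polar datum, whose attributes we mark with a prime. Note that $Q'\subset Q$.

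\begin{prop}\label{p:refine}
{\em(a)} If $\bC^{K(s-),\psi_{X+Y}}\neq0$, then $\bC(x,X+Y,s-)\neq0$.

\smallskip\noindent{\em(b)} The category $\bC(x,X+Y,s-)$ is contained in $\bC(x,X,s)$, and the action functor
$$\Ind_{Q'}^Q\,\bC(x,X+Y,s-)\to\bC(x,X,s)$$
is adjointable.
\end{prop}

\begin{proof}
Put $\bE=\bC(x,X,s)$ and $\fn=[Y,\fh]$, so that $\fh=\fh'\oplus\fn$. The group
$$A=K(s/2)/K(s)=\fh_{>s/2}/\fh_{>s}$$
is a vector group. It acts on $\bE$, after a twist by the character $\psi_X$ of $K(s/2)$. So $\bE$ is a $Q$-equivariant module over $\Dmod(A^*)$, where
$$A^*=\fh_{\geq-s}/\fh_{\geq-s/2}.$$
Here $\fh_{\geq0}$ acts on $A^*$ by the adjoint action, and the other summands of $\fq$ act trivially.

Let $Z\subset Z_1\subset A^*$ be the images of $Y+\fh'_{>-s}$ and $Y+\fh_{>-s}$. They consist of the characters that agree with $\psi_Y$ on $\fh'_{\geq s}\oplus\fn_{>s/2}$ and on $\fh_{\geq s}$, respectively. Hence
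$$\bE|_Z=\bC(x,X+Y,s-),\qquad\bE|_{Z_1}=\bC^{K(s-),\psi_{X+Y}}.$$

The group $Q'$ preserves $Z$. We claim that
\begin{equation}\label{e:slice}
Q^+\times^{Q'^+}Z\to Z_1
\end{equation}
is an isomorphism. The source has coordinates $n=\sum n_j$ and $z=\sum z_j$, where $0<j<s/2$, $n_j\in\fn_j$ and $z_j\in\fh'_{j-s}$. The map is $(n,z)\mapsto\Ad(e^n)(Y+z)$. Its component of degree $j-s$ is
$$[n_j,Y]+z_j+(\text{a polynomial in the coordinates of index}<j).$$
Since $\on{ad}Y$ is bijective on $\fn$, this proves the claim.

By \secref{sss:Mackey}, the category $\bE|_{Z_1}$ is therefore induced from $\bE|_Z$. This gives (a).

Moreover, \eqref{e:slice} shows that $Q\times^{Q'}Z=L\times^{L'}Z_1$. The map from this variety to $A^*$ is a base change of $L/L'\to\fh_{-s}$, $l\mapsto\Ad(l)Y$. The latter map is finite: $L'$ has finite index in the stabilizer of $Y$, and the orbit is closed by \secref{sss:Vinberg}(ii). So (b) follows from \secref{sss:Mackey}.
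\end{proof}

\section{The Jacquet modules on a type}\label{s:Jacquet}

\ssec{Statement}

\sssec{}

Let $\tau=(x,X,\chi)$ be a type for $M$. We may view $(x,X)$ as a polar datum for $G$, with the same torus $S$. This torus contains $\lambda$, so its centralizer in $\fg((t))$ lies in $\fm((t))$. Hence the datum is in normal form for $G$ as well.

Put $x_a=x+a\lambda$ for $a\in\BR$. Call $a$ a \emph{wall} if $\lambda$ acts non-trivially on $\fg^r_{x_a,r/2}$ for some $r\geq0$. The walls form a discrete set. If $a$ is not a wall, then these spaces lie in $\fm((t))$, and $\tau_a=(x_a,X,\chi)$ is a type for $G$.

\begin{thm}\label{t:Jacquet}
Let $\bC$ be any $LG$-category, and suppose that $a$ is not a wall. Then averaging and projection define equivalences
$$(\bC^{LU})^\tau\overset\sim\longrightarrow\bC^{\tau_a}\overset\sim\longrightarrow(\bC_{LU^-})^\tau,$$
and their composition is $\Upsilon$.
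\end{thm}

\ssec{Proof of \thmref{t:Jacquet}}

\sssec{Step 1}

Put $K_a=K(x_a,X,0)$. Decomposing its Lie algebra under $\lambda$, we obtain
$$K_a=K_a^-\cdot K^M\cdot K_a^+,\qquad K_a^-\subset LU^-,\quad K^+_a\subset LU,$$
where $K^M$ is the group attached to $\tau$ in $LM$. The character $\psi_X$ is trivial on $K_a^\pm$, because $X\in\fm((t))$.

As $a\to+\infty$, the groups $K_a^+$ increase and exhaust $LU$, while the groups $K_a^-$ decrease and have trivial intersection. As $a\to-\infty$ the roles are reversed. For $a\leq b$ put
$$\bC_{a,b}=\bC^{K_a\cap K_b,\psi_X},\qquad K_a\cap K_b=K_b^-\cdot K^M\cdot K_a^+.$$
If $a\leq a'$ and $b\leq b'$, then by \secref{sss:inv}(i), averaging over $K_b^-$ gives a functor $\bC_{a',b'}\to\bC_{a,b}$. For $b=b'$ it is an inclusion. For $a=a'$ it is right adjoint to an inclusion.

\sssec{Step 2}\label{sss:limcolim}

Let $\bC_0=\bC^{K^M,\psi_X}$. By \secref{sss:inv}(ii), the category $\bC_0^{K_a^+}$ is the colimit of its subcategories $\bC_{a,b}$ as $b\to+\infty$. It is therefore their limit along the right adjoints. In the same way, $\bC_0^{K_b^-}$ is the colimit of its subcategories $\bC_{a,b}$ as $a\to-\infty$. The diagonal $a=b$ is cofinal in both directions, so
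\begin{align*}
(\bC^{LU})^{K^M,\psi_X}&=\lim_{a\to+\infty}\ \lim_{b\to+\infty}\bC_{a,b}=\lim_{a\to+\infty}\bC(x_a,X),\\
(\bC_{LU^-})^{K^M,\psi_X}&=\colim_{b\to-\infty}\ \colim_{a\to-\infty}\bC_{a,b}=\colim_{a\to-\infty}\bC(x_a,X).
\end{align*}
These are the limit and the colimit of one diagram. Its transition functors are
\begin{equation}\label{e:transition}
\Av_*^{K_a^-}=\Av_*^{K_a,\psi_X}:\bC(x_b,X)\to\bC(x_a,X),\qquad a\leq b.
\end{equation}

An object of $\bC$ and its average over $K_a^-$ have the same image in $\bC_{LU^-}$. Hence $\Upsilon$ is the canonical functor from the limit to the colimit.

\sssec{Step 3}

The diagram is $S$-equivariant, and passage to $\chi$-monodromic objects commutes with limits and colimits. So it remains to show that \eqref{e:transition} is an equivalence on $\chi$-monodromic objects when $a$ and $b$ are not walls.

The group $K_a$ is constant between consecutive walls. We may therefore assume that $a=c-\eps$ and $b=c+\eps$ for a wall $c$. Consider the group $L$ and the space $V$ attached to $(x_c,X)$. The centralizer of $\lambda$ in $L$ and the space $V_0$ are the corresponding objects for the generic datum $(x,X)$ of $M$. So $\lambda$ is regular for $L$, and $S$ acts trivially on $V_0$.

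By \eqref{e:nearby}, our functor is the one in \lemref{l:Heis}(b), with $\bE=\bC(x_c,X)$ and $\mu=\lambda$. It is an equivalence.\qed

\section{Existence of types}\label{s:exist}

In this section we prove \thmref{t:structure}(a). We extend the ground field finitely many times, without reflecting this in the notation.

\ssec{Lowering the depth}

\sssec{}

Let $(x,X)$ be a polar datum in normal form, and suppose that $\bC(x,X,s_0)\neq0$ for some $s_0$ smaller than its depths. Let $s$ be the infimum of the numbers $s'\geq0$ such that $\bC(y,X,s')\neq0$ for some $y\in\BA_X$. This number is unchanged by extension of scalars.

\begin{lem}\label{l:attained}
The infimum is attained.
\end{lem}

\begin{proof}
Take a sequence $(y_n,s_n)$ with $\bC(y_n,X,s_n)\neq0$ and $s_n\to s$. By \secref{sss:apartment} we may translate the $y_n$ by $X_*(S)$, and so assume that $y_n\to y$.

The inequalities defining $\fk(y,X,s)$ are strict, the degrees are discrete, and $S$ has finitely many weights. Hence $K(y,X,s)\subset K(y_n,X,s_n)$ for large $n$. It follows that $\bC(y,X,s)\supset\bC(y_n,X,s_n)\neq0$.
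\end{proof}

\begin{prop}\label{p:lower}
If $s>0$, then after an extension of scalars there is a polar datum $(y,X+Y)$ in normal form, with $Y\neq0$ of degree $-s$, such that $\bC(y,X+Y,s-)\neq0$.
\end{prop}

\sssec{Proof, Step 1}

By \lemref{l:attained} we may assume that $\bC(x,X,s)\neq0$. The vector group $K(s-)/K(s)=\fh_s$ acts on this category. By \secref{sss:detect}(ii), after extending scalars we find $\xi\in\fh_{-s}$ such that
$$\bE:=\bC^{K(s-),\psi_{X+\xi}}\neq0.$$

Let $\xi=Y+Z$ be the Jordan decomposition, with $Y$ semisimple. Apply \secref{sss:Vinberg}(i) to the datum $(x,X+Y)$. We obtain a cocharacter $\mu$ of $L$ that fixes $Y$, and for which $Z$ has weight $2$. (If $Z=0$, take $\mu=0$.) After conjugating by $L$, we may assume that $(x,X+Y)$ is in normal form and that $\mu\in X_*(S)$.

Put $y=x+\eps\mu$ with $\eps>0$ small. Then $y$ lies in $\BA_{X+Y}\subset\BA_X$.

\sssec{Proof, Step 2}

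We claim that
\begin{equation}\label{e:kill}
\bC^{K(y,X,s-),\psi_{X+Y}}\neq0.
\end{equation}

The depths of $X$ exceed $s$. So by \eqref{e:brackets}, the $\fh$-component of $[V,V\oplus\fk(s-)]$ has degree greater than $s$, and $\psi_\xi$ vanishes on this bracket. It follows from \lemref{l:groups} that $V$ normalizes the pair $(K(s-),\psi_{X+\xi})$, and that $\Heis(V)$ acts on $\bE$ with the exponential central character.

Let $V_+\subset V$ be the sum of the positive weight spaces of $\mu$. It is isotropic, so $\bE^{V_+}\neq0$ by \lemref{l:Heis}(a). Now
$$\fk(y,X,s-)=\fk(x,X,s)\oplus(\fh_{x,s})_{\mu\geq0}\oplus V_+\ \subset\ \fk(x,X,s-)\oplus V_+.$$
The functional $\psi_Z$ vanishes on the left-hand side, because $Z$ pairs only with the vectors of weight $-2$ in $\fh_{x,s}$. So the category in \eqref{e:kill} contains $\bE^{V_+}$, and the claim follows.

\sssec{Proof, Step 3}

If $Y=0$, then \eqref{e:kill} says that $\bC(y,X,s-)\neq0$. This contradicts the definition of $s$. So $Y\neq0$, and \propref{p:refine}(a), applied at $y$, gives $\bC(y,X+Y,s-)\neq0$.\qed

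\ssec{Proof of \thmref{t:structure}(a)}

Let $\bC\neq0$. By \secref{sss:inv}(ii), we have $\bC(0,0,s_0)\neq0$ for large $s_0$. Apply \propref{p:lower} repeatedly. Each application adds to $X$ a depth that is smaller than the previous ones, and depths lie in $\frac1{n!}\BZ_{>0}$. So the process stops, and we arrive at a polar datum in normal form with $\bC(x,X)\neq0$.

Choose $\mu\in X_*(S)_\BR$ on which no non-zero weight of $S$ in $\fg$ vanishes. Then $(x+\eps\mu,X)$ is generic. By \eqref{e:nearby} and \lemref{l:Heis}(a), we have $\bC(x+\eps\mu,X)\neq0$. By \secref{sss:detect}(iii), after one more extension of scalars its $\chi$-monodromic part is non-zero for some $\chi$.\qed

\section{Spectrally finite categories}\label{s:fin}

\ssec{Properness}

\begin{prop}\label{p:proper}
For every type $\tau$, the action functor
$$\Lambda_\tau:\Ind_Q^{LG}(\bC^\tau)\to\bC$$
is adjointable.
\end{prop}

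\begin{proof}
Let $r_1>\dots>r_m$ be the depths of $X$, and put $r_{m+1}=0$. For $0\leq j\leq m$ let $X^{(j)}=X_{r_1}+\dots+X_{r_j}$. Let $Q_j$ be the group $Q$ of the datum $(x,X^{(j)})$, and put $\bE_j=\bC(x,X^{(j)},r_{j+1})$. The group $Q_0$ is a parahoric, and $Q_m=Q$.

The inclusions
$$\bE_0\subset\bC,\qquad\bE_j\subset\bC(x,X^{(j)},r_j-)\ \ (j\geq1),\qquad\bC^\tau\subset\bE_m$$
are adjointable as functors of $Q_0$-, $Q_j$- and $Q_m$-categories, respectively. Indeed, their right adjoints are given by averaging over normal subgroups and by $\pi_\chi$.

Combining this with \propref{p:refine}(b), we find that each functor $\Ind_{Q_j}^{Q_{j-1}}\bE_j\to\bE_{j-1}$ is adjointable. By \secref{sss:parahoric}, so is $\Ind_{Q_0}^{LG}\bE_0\to\bC$. The functor $\Lambda_\tau$ is a composition of functors induced from these.
\end{proof}

\begin{cor}\label{c:test}
Let $\Phi:\bC\to\bC'$ be an $LG$-functor that induces an equivalence $\bC^\tau\to\bC'^\tau$ for every type $\tau$ over $k$. Then it induces an equivalence $\bC^\fin\to\bC'^\fin$.
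\end{cor}

\begin{proof}
Let $R_\tau$ be the right adjoint of $\Lambda_\tau$. The functor $\Phi$ commutes with $\Lambda_\tau$ and $R_\tau$, and it is an equivalence on the source of $\Lambda_\tau$. So for any object $e$ of that source and any $c\in\bC$,
$$\CHom(\Lambda_\tau e,c)=\CHom(e,R_\tau c)\simeq\CHom(\Phi e,R_\tau\Phi c)=\CHom(\Phi\Lambda_\tau e,\Phi c).$$
The objects $\Lambda_\tau e$ generate $\bC^\fin$ under colimits. Hence $\Phi$ is fully faithful on $\bC^\fin$. The image of this subcategory is closed under colimits and contains the generators of $\bC'^\fin$.
\end{proof}

\ssec{Intertwining of types}

\sssec{}

For a polar datum write $\fk=\fk(0)$. Its annihilator is
$$\fk^\perp=\fh_{\geq0}\oplus\bigoplus_{r>0}\fg^r_{\geq-r/2}.$$

\begin{lem}\label{l:Hensel}
Every element of $X+\fk^\perp$ is conjugate under $Q^+$ to an element of $X+\fh_{\geq0}$.
\end{lem}

\begin{proof}
Define the \emph{excess} of a vector in $\fg^r_j$, for $r>0$, to be $j+r/2$. Let $Y\in\fk^\perp$, and let $Y'\in\fg^r$ be a component of $Y$ of the smallest excess $d\geq0$. Write $Y'=[X_r,Z]$ with $Z\in\fg^r_{r/2+d}$.

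By \eqref{e:brackets}, both $[Z,X-X_r]$ and $[Z,\fk^\perp]$ are sums of vectors that lie in $\fh_{\geq0}$ or have excess greater than $d$. Also $[Z,X]\in\fk^\perp$. So, up to such vectors,
$$\Ad(e^Z)(X+Y)=X+Y-Y'.$$
The possible excesses form a discrete set. Repeating this step, we obtain a convergent product in $Q^+$ that removes all the components outside $\fh$.
\end{proof}

\begin{prop}\label{p:intertwine}
If $e_{\tau'}\star\CF\star e_\tau\neq0$ for some $\CF\in\Dmod(LG)$, then $\tau$ and $\tau'$ are associate.
\end{prop}

\begin{proof}
Write $K=K(0)$ for $\tau$, and use primes for $\tau'$. Monodromic categories are generated by equivariant objects. So there is a non-zero D-module on $LG$ that is equivariant on the left for $(S'K',\chi',\psi_{X'})$ and on the right for $(SK,\chi,\psi_X)$. By \secref{sss:detect}(i), it has a non-zero fiber at some field-valued point $g$. It follows that:

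\smallskip
$(*)$ The two character sheaves agree on every connected subgroup of $S'K'\cap g(SK)g^{-1}$.

\smallskip
Condition $(*)$ is preserved when $g$ is replaced by an element of $Q'gQ$.

Applied to $K'\cap gKg^{-1}$, it says that $X'+\fk'^\perp$ meets $\Ad(g)(X+\fk^\perp)$. By \lemref{l:Hensel} we may change $g$ so that
$$\Ad(g)(X+Y)=X'+Y',\qquad Y\in\fh_{\geq0},\quad Y'\in\fh'_{\geq0}.$$
The element $Y$ commutes with $X$, and its eigenvalues are integral over $k[[t]]$. So on each generalized eigenspace of $X+Y$, the semisimple element $X$ acts by the polar part of the eigenvalue. The same holds for $X'$. Hence $\Ad(g)X=X'$.

Let $H$ and $H'$ be the centralizers of $X$ and $X'$; they are connected reductive groups over the field of Laurent series. Move $x$ to a nearby rational point of $\BA_X$, which changes none of our groups. The grading then presents $LH$ as a twisted loop group, and $\fh_{\geq0}$ as a parahoric subalgebra. Since $\fh_0=\fs$, the group $I=S\cdot\exp(\fh_{>0})\subset Q$ is an Iwahori subgroup of $LH$. Define $I'$ in the same way.

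Now $I'$ and $gIg^{-1}$ are Iwahori subgroups of $LH'$. By the Bruhat decomposition they have a common maximal torus, and all maximal tori in an Iwahori subgroup are conjugate. Replacing $g$ by an element of $I'gI$, we obtain $gSg^{-1}=S'$, still with $\Ad(g)X=X'$. Then $(*)$ shows that $g$ carries $\chi$ to $\chi'$.
\end{proof}

\ssec{Proof of \thmref{t:structure}(b) and (c)}

\sssec{Point (b)}

Suppose that $\bC$ is spectrally finite, and that $\tau'$ occurs in $\bC_{k'}$. Then $e_{\tau'}\star\CF\star e_\tau\neq0$ for some $\CF$ and some type $\tau$ over $k$. By \propref{p:intertwine}, $\tau'$ is rational.

Conversely, suppose that only rational types occur. Consider the $LG$-category $\bC'=\bC/\bC^\fin$. No type defined over $k$ occurs in it, since $\bC\mapsto\bC^\tau$ commutes with colimits.

If $\bC'\neq0$, then by point (a) some type $\tau'$ occurs in $\bC'_{k'}$. It also occurs in $\bC_{k'}$, so it is rational. By \lemref{l:descend} it is conjugate to a type over $k$, which then occurs in $\bC'$. This is a contradiction, so $\bC=\bC^\fin$.

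\sssec{Point (c)}

Fix a class $\fb$, and let $\bC'\subset\bC$ be generated by the $\bC_{\fb'}$ with $\fb'\neq\fb$. By \propref{p:intertwine}, $\bC'^\tau=0$ for $\tau\in\fb$.

The functor $R_\tau$ commutes with the inclusion $\bC'\to\bC$, so it vanishes on $\bC'$. Hence there are no morphisms from $\bC_\fb$ to $\bC'$. This holds for every $\fb$, so $\bigoplus_\fb\bC_\fb\to\bC$ is fully faithful. Its image is $\bC^\fin$.\qed

\ssec{Proof of the main theorem}

All the results of this section and the previous one apply to $M$ in place of $G$.

\sssec{Proof of \thmref{t:main}}

By \thmref{t:Jacquet}, the functor $\Upsilon$ is an equivalence on every type for $M$, over every extension of $k$. So point (a) follows from \corref{c:test}.

Let $\bC$ be spectrally finite. Suppose that a type $\tau$ for $M$ occurs in $\bC^{LU}$ or $\bC_{LU^-}$ over some $k'$. By \thmref{t:Jacquet}, the type $\tau_a$ occurs in $\bC_{k'}$. It is rational by \thmref{t:structure}(b). Hence so is $\tau$, which has the same $X$, $S$ and $\chi$. By \thmref{t:structure}(b) for $M$, both Jacquet modules are spectrally finite. Together with (a), this proves (b).

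For (c), consider the kernel of $\Upsilon$, and the quotient of $\bC_{LU^-}$ by the subcategory generated by the image of $\Upsilon$. These are $LM$-categories in which no type occurs, over any extension of $k$. They vanish by \thmref{t:structure}(a).\qed

\sssec{Proof of \corref{c:adj}}

By adjunction,
$$\Funct_{LG}(\Ind_P^G(\bD),\bC)=\Funct_{LM}(\bD,\bC^{LU}).$$
An $LM$-functor out of a spectrally finite category takes values in the spectrally finite part of its target. So (a) follows from \thmref{t:main}(a).

In (b), the functor \eqref{e:Ups} is an equivalence. So $\bC_{LU^-}$ is a retract of $\bC$, and hence is dualizable. Its dual is
$$\Funct(\bC_{LU^-},\Vect)=(\bC^\vee)^{LU^-}.$$
The part of $\bC^\vee_{k'}$ of type $(x,X,\chi)$ is dual to the part of $\bC_{k'}$ of type $(x,-X,-\chi)$. So $\bC^\vee$ is spectrally finite by \thmref{t:structure}(b). It remains to apply \thmref{t:main}(b) to $\bC^\vee$, with $P$ and $P^-$ interchanged.\qed

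\section{Failure of the unrestricted conjecture}\label{s:false}

\ssec{The Gamma sheaf}

Let $L$ be a connected reductive group of semisimple rank one with maximal torus $T$. Let $N$ and $N'$ be the two root subgroups.

\begin{lem}\label{l:Gamma}
The unit of the convolution category $\Dmod(N\backslash L/N)$ is not in the image of
$$\Av_*^N:\Dmod(N'\backslash L/N)\to\Dmod(N\backslash L/N).$$
\end{lem}

\begin{proof}
Suppose that it is. Let $\psi$ be a non-trivial character of $N$, and let $\bE$ be the category of D-modules on $L$ that are $(N,\psi)$-equivariant on the right. Convolving with objects of $\bE^N$, we find that
$$\Av_*^N:\bE^{N'}\to\bE^N$$
is essentially surjective.

In each of these two categories only the open Bruhat cell supports non-zero objects. So each is a free $\Dmod(T)$-module of rank one. The functor is $\Dmod(T)$-linear, so it is convolution with some $\gamma\in\Dmod(T)$. Essential surjectivity means that $\gamma$ is invertible.

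We compute $\gamma$ in $SL_2$, with $N$ upper triangular. The quotients $N'\backslash SL_2$ and $N\backslash SL_2$ are parametrized by the top row $(a,b)$ and the bottom row $(c,d)$. An object of $\bE^{N'}$ has the form $\CF(a)\otimes\exp(b/a)$ on the locus $a\neq0$. Averaging integrates over the line $ad-bc=1$. At $d=0$ the result is
$$\int_a\CF(a)\otimes\exp(-1/ac).$$
So, up to a shift and a translation, $\gamma$ is the direct image of the exponential D-module along a coroot $\BG_m\to T$.

The Mellin transform of the exponential D-module is $k[y^{\pm1}]\,e^y$, viewed as a module over $k[z]$, where $z=y\partial_y$. The operator $z$ never lowers the order of vanishing at $y=0$, so this module is not finitely generated. The Mellin transform of $\gamma$ is its pullback along a surjective linear map $\ft^*\to\BA^1$, which is not finitely generated either. But an invertible object of $\QCoh(\ft^*)$ is perfect. This is a contradiction.
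\end{proof}

\ssec{Proof of \thmref{t:false}}

\sssec{Step 1}

Take $X=0$, and take $x$ inside an alcove. Choose it so that the line $x+a\lambda$ meets the affine root hyperplanes one at a time. It does meet some of them, since $P\neq G$. Then $K_0=I^+$ is the pro-unipotent radical of an Iwahori subgroup $I$, and $K^M=I^+\cap LM$.

Suppose that $\Upsilon$ is an equivalence for $\Dmod(LG)$. Then it is an equivalence for the retract
$$\bC=\Dmod(LG/I^+).$$
The monoidal category $\CH=\bC^{I^+}$ acts on $\bC$ on the right, commuting with $LG$. Let $\mathbf 1\in\CH$ be its unit. By \secref{sss:limcolim}, the functor $\Upsilon$ factors on $K^M$-invariants as
$$(\bC^{LU})^{K^M}\overset{\on{ev}}\longrightarrow\CH\overset{\on{ins}}\longrightarrow(\bC_{LU^-})^{K^M}.$$
These are the projection from the limit and the insertion into the colimit. Both commute with the right action of $\CH$.

Let $\tilde e$ be the object with $\Upsilon(\tilde e)\simeq\on{ins}(\mathbf 1)$, and put $e=\on{ev}(\tilde e)$. Then $\on{ins}(e)\simeq\on{ins}(\mathbf 1)$. We will show that $e\simeq\mathbf 1$.

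\sssec{Step 2}

We claim that $e$ is supported on the closed cell $I/I^+=T$.

Let $\chi$ be a character sheaf on $T$ over an extension $k'$, and put $\bC'=\bC_{k'}\star\pi_\chi$. Suppose that $a$ is not a wall. On each Bruhat cell in $K_a\backslash LG/I^+$, the left and right actions of $T$ differ by an element of the Weyl group $W$. So $\bC'^{K_a}$ is the direct sum of its $\chi'$-monodromic parts for the left action, with $\chi'\in W\chi$.

By \thmref{t:Jacquet}, the functor $\on{ins}$ is therefore an equivalence for $\bC'$. It follows that $e\star\pi_\chi\simeq\pi_\chi$.

Thus the $!$-restriction of $e$ to any cell other than $T$ is annihilated by all the $\pi_\chi$. By \secref{sss:detect}(iii) it is zero, and the claim follows.

\sssec{Step 3}

Let $\omega\in(\bC^{LU})^{K^M}$ be the direct image of the dualizing sheaf of the orbit $LU\cdot I^+/I^+$, and put $h=\on{ev}(\omega)$. We have
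$$\Upsilon(\tilde e\star h)\simeq\on{ins}(\mathbf 1)\star h\simeq\on{ins}(h)\simeq\Upsilon(\omega).$$
Since $\Upsilon$ is an equivalence, $\tilde e\star h\simeq\omega$. Applying $\on{ev}$, we get $e\star h\simeq h$.

The orbit meets $I/I^+$ only at the base point, because $LU\cap I\subset I^+$. Averaging over $K_0^-\subset I^+$ commutes with $!$-restriction to $I/I^+$, and is the identity there. So the $!$-restriction of $h$ to $T$ is $\mathbf 1$.

By Step 2, convolution with $e$ commutes with this restriction. Restricting $e\star h\simeq h$ to $T$, we obtain $e\simeq\mathbf 1$.

\sssec{Step 4}

The object $e$ comes from the limit of the diagram \eqref{e:transition}. Hence $\mathbf 1$ lies in the image of
$$\Av_*^{I^+}:\bC^{K_{c+\eps}}\to\bC^{K_0}=\CH,$$
where $c$ is the smallest positive wall.

Let $Q$ be the parahoric subgroup attached to $x_c$. It contains $K_0$ and $K_{c+\eps}$, and its reductive quotient $L$ has semisimple rank one. The images of $K_0$ and $K_{c+\eps}$ in $L$ are the two root subgroups $N$ and $N'$. Averaging over $I^+$ commutes with $!$-restriction to $Q/I^+=L/N$.

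So the unit of $\Dmod(N\backslash L/N)$ is the average of an object of $\Dmod(N'\backslash L/N)$. This contradicts \lemref{l:Gamma}.\qed

\begin{rem}
By \thmref{t:main}(c), the image of $\Upsilon$ always generates the target. So for $\Dmod(LG)$ it is full faithfulness that fails.
\end{rem}

\end{document}
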